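\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theointro}{Theorem}
\newtheorem{corointro}[theointro]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[prop]{Remark}
\newtheorem*{remas}{Remarks}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\KK}{\mathbb K}
\newcommand{\FF}{\mathbb F}
\newcommand{\NN}{\mathcal N}
\newcommand{\MM}{\mathcal M}
\newcommand{\Cc}{\mathfrak C}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hull}{\mathrm{Hull}}

\begin{document}
\title[Cores for groups acting on buildings of type $A$]
{Cores and length spectrum rigidity for groups acting on Euclidean buildings of type $A$}
\author{Claude}
\date{Autonomous unpublished manuscript}

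\begin{abstract}
We extend the theory of minimal invariant subtrees to the Euclidean building of $\PGL_n$ over a valued field. Every reductive action of any group preserves a \emph{core}, a minimal invariant retract which is contractible and convex for the Hilbert metric. The core depends only on the length spectrum. For an irreducible action it is the space of minimal subadditive majorants of the top eigenvalue function. For $n=3$, the cores are exactly the minimal closed invariant subspaces that are weakly convex in the sense of Parreau. For degenerations of Hitchin representations in any rank the core is cobounded, and it is cocompact when the systole is positive. The main tool is the order on the space of norms.
\end{abstract}

\maketitle

\section*{Introduction}

An irreducible action on a real tree has a minimal invariant subtree, and this subtree is determined by the translation lengths (Culler--Morgan \cite{CM}, Alperin--Bass \cite{AB}). This is what turns the boundary points of $\SL_2$-character varieties, which are length functions, into geometric objects. In higher rank, boundary points are length spectra of actions on Euclidean buildings \cite{Par12}. The building is far from unique, and we know of no general counterpart to the minimal subtree. The rigidity theorems of Quint \cite{Quint} and Kleiner--Leeb \cite{KL} suggest that convex subsets cannot play this role.

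In \cite{Par22}, Parreau raised the problem of finding, for an action on a Euclidean building, a good invariant subspace that carries the length spectrum. She introduced weak convexity for this purpose, and built cocompact weakly convex subspaces for punctured surface groups in $\PGL_3$ with Fock--Goncharov parameters in an open cone. Loftin, Tamburelli and Wolf \cite{LTW} obtained weakly convex surfaces for limits along rays of cubic differentials. Burger, Iozzi, Parreau and Pozzetti \cite{BIPPb} found a subspace with a universal property for surface groups acting on products of two trees. For Hitchin components in any rank, Reid \cite{Reid} associated an abstract dual space with each boundary current. Flamm and Parreau \cite{FP} describe degenerations of convex projective manifolds by non-Archimedean Hilbert geometries.

All these constructions rely on a surface or on a convex domain. We solve the problem in type $A$ with no hypothesis on the group, and we prove the analogue of the Culler--Morgan theorem.

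\medskip
We now give the definitions and the statements. Let $\KK$ be a spherically complete ultrametric field; every ultrametric field embeds in one. Let $\NN$ be the set of logarithms of ultrametric norms on $\KK^n$, and put
\[
\delta(x,y)=\sup_{v\neq0}\big(x(v)-y(v)\big),\qquad d(x,y)=\delta(x,y)+\delta(y,x).
\]
The quotient $X=\NN/\RR$ is the building of $\PGL_n(\KK)$, and $d$ is its \emph{Hilbert metric}. For $n=3$ it is the hexagonal metric of \cite{Par22}. The group $\PGL_n(\KK)$ acts on $\NN$ by $gx=x\circ g^{-1}+\frac1n\log|\det g|$.

The \emph{$\Cc$-length} of $g$ is the list of logarithms of the absolute values of its eigenvalues, in nonincreasing order and normalized to have sum zero. For a representation $\rho:\Ga\to\PGL_n(\KK)$, let $\lambda_\rho(\ga)$ be the first coordinate of the $\Cc$-length of $\rho(\ga)$. When $n=3$, the function $\lambda_\rho$ determines the whole $\Cc$-length spectrum. We call $\rho$ \emph{reductive} if it is completely reducible over an algebraic closure of $\KK$.

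A nonempty subset $Y\subset X$ is a \emph{retract} if there is a retraction of $\NN$ onto the preimage of $Y$ that does not increase $\delta$. A retract is closed and contractible, and any two of its points are joined within it by a $d$-geodesic of $X$. For $n=2$ the retracts are the closed subtrees. A \emph{core} of $\rho$ is a minimal invariant retract.

For a class function $\lambda:\Ga\to\RR$, let $\MM(\lambda)$ be the set of minimal elements, for the pointwise order, of
\[
\{f:\Ga\to\RR\ :\ f\geq\lambda,\ \ f(\ga\eta)\leq f(\ga)+f(\eta)\text{ for all }\ga,\eta\}.
\]
We give it the distance $\sup_\ga|f(\ga)-f'(\ga)|$ and the action of $\Ga$ by conjugation.

\begin{theointro}\label{core}
Let $\Ga$ be any group and let $\rho:\Ga\to\PGL_n(\KK)$ be reductive.
\begin{enumerate}
\item Every invariant retract, in particular $X$, contains a core.
\item Let $\rho'$ be a reductive representation of $\Ga$, in any dimension and over any spherically complete field. Let $Y$ and $Y'$ be cores of $\rho$ and $\rho'$. Then $\lambda_\rho=\lambda_{\rho'}$ if and only if there is an equivariant $\delta$-preserving bijection between the preimages of $Y$ and $Y'$. In that case $Y$ and $Y'$ are equivariantly isometric.
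\item If $\rho$ is absolutely irreducible, the map $y\mapsto(\ga\mapsto\delta(y,\ga y))$ is an equivariant isometry from any core onto $\MM(\lambda_\rho)$.
\end{enumerate}
\end{theointro}

Semisimplification does not change length spectra. So every boundary point of the compactification of \cite{Par12}, for any finitely generated group and any $n$, has a well-defined core.

Inequalities between length spectra also have a geometric meaning, as they do for hyperbolic manifolds \cite{Thu,GK}.

\begin{theointro}\label{domination}
Let $\rho,\rho'$ be representations of $\Ga$ as above, with only $\rho'$ assumed reductive, and let $c>0$. Then $\lambda_{\rho'}\leq c\lambda_\rho$ if and only if there is an equivariant map $\phi:\NN\to\NN'$ with $\delta(\phi x,\phi y)\leq c\,\delta(x,y)$ for all $x,y$. Such a map induces a $c$-Lipschitz map between the buildings.
\end{theointro}

We turn to the buildings of type $A_2$. Recall that $X$ has a vector-valued distance $d^\Cc$, with values in the closed Weyl chamber. A subset $Y$ is \emph{weakly convex} if any two of its points are joined within $Y$ by a continuous path along which $d^\Cc$ is additive. (In \cite{Par22} the paths are also piecewise affine. We do not require this.)

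\begin{theointro}\label{ranktwo}
For $n=3$, a nonempty closed subset of $X$ is weakly convex if and only if it is a retract.
\end{theointro}

\begin{corointro}\label{coro}
Let $\rho:\Ga\to\PGL_3(\KK)$ be reductive. Every nonempty closed invariant weakly convex subspace contains a minimal one. Up to equivariant isometry for $d$, this minimal subspace depends only on the $\Cc$-length spectrum of $\rho$. Whether $\rho$ preserves a nonempty closed cocompact weakly convex subspace also depends only on that spectrum.
\end{corointro}

In the last part we apply the theory to a closed oriented surface $S$ of genus at least $2$, with $\Ga=\pi_1(S)$. A boundary point of the Hitchin component in $\PGL_n(\RR)$ is a function $L=(L_1,\dots,L_n)$ from $\Ga$ to the closed Weyl chamber, defined up to scaling. Its \emph{systole} is $\inf_{\ga\neq1}\|L(\ga)\|$. For $n\geq3$, the points of positive systole form a nonempty open subset of the boundary \cite{BIPPa}.

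\begin{theointro}\label{hitchin}
Let $L$ be a boundary point of the Hitchin component, let $1\leq k<n$, and put $\lambda_k=L_1+\dots+L_k$.
\begin{enumerate}
\item The space $\MM(\lambda_k)$ is complete, geodesic and contractible, and $\Ga$ acts on it coboundedly.
\item If $L$ has positive systole, then $\MM(\lambda_k)$ is a proper metric space, on which $\Ga$ acts freely, properly and cocompactly.
\item The space $\MM(\lambda_1)$ embeds equivariantly and isometrically, as a retract, in the building of every reductive representation $\Ga\to\PGL_n(\KK)$ with $\Cc$-length spectrum $L$.
\end{enumerate}
\end{theointro}

\begin{remas}
(1) The spaces $\MM(\lambda_k)$, whose points are functions on $\Ga$, recover all of $L$: we have $\lambda_k(\ga)=\lim f(\ga^m)/m$ for any $f\in\MM(\lambda_k)$.

(2) For undistorted actions of hyperbolic groups, we also give a necessary and sufficient condition for the core to be cobounded (Proposition \ref{cobounded}).

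(3) Some questions are left open. For $n\geq4$ we prove that the core is convex for the Hilbert metric, not for $d^\Cc$. At points of zero systole we prove coboundedness, not cocompactness. Exotic buildings are not treated.
\end{remas}

The proofs combine several known ideas. The hull of Section \ref{prelim} is the MacNeille completion \cite{Mac}, a directed form of Isbell's injective hull \cite{Isb,HK}. The injectivity of the space of norms was observed by Haettel \cite{Hae}. Lemma \ref{average} is the construction of extremal norms of Rota and Strang \cite{RS}; see \cite{Bre} for the ultrametric case. The use of rigidity in Section \ref{cores} follows the theory of injective envelopes \cite{Isb,Ham}. The analogue of Theorem \ref{ranktwo} for the $\ell^1$-plane is known \cite{Epp}, and Proposition \ref{cobounded} adapts an argument of Lang \cite{Lang}. The description of points by functions on the circle in Section \ref{deg} is close in spirit to the dual space of \cite{Reid}.

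The paper is organized as follows. Section \ref{prelim} describes the order on norms and the hull of a subset. Section \ref{cores} contains the proofs of Theorems \ref{core} and \ref{domination}. Weak convexity is studied in Section \ref{weak}, and degenerations of Hitchin representations in Section \ref{deg}.

\section{Geometric preliminaries}\label{prelim}

\subsection{The space of norms}
Let $V$ be a $\KK$-vector space of dimension $n$. A \emph{norm} is a function $x:V\to\RR\cup\{-\infty\}$, finite on $V-\{0\}$, such that
\[
x(cv)=\log|c|+x(v),\qquad x(v+w)\leq\max(x(v),x(w)).
\]
We recall the following standard facts \cite{GI,Par00,BE}. Any two norms $x,y$ are split by a common basis $(e_i)$: we have $x(\sum c_ie_i)=\max(\log|c_i|+x(e_i))$, and likewise for $y$. The differences $x(e_i)-y(e_i)$, listed as $t_1\geq\dots\geq t_n$, do not depend on the basis, and their sum is an additive cocycle in $(x,y)$. The vector $d^\Cc(x,y)$ is the projection of $(t_i)$ to the hyperplane of sum zero. Its Euclidean length is a complete $\mathrm{CAT}(0)$ metric on $X$. Finally $\delta(x,y)=t_1$ and $d(x,y)=t_1-t_n$.

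The function $\delta$ satisfies the triangle inequality, and may be negative. We identify subsets of $X$ with the subsets of $\NN$ that are invariant under adding constants.

It is convenient to let $\Ga$ act through the group of all transformations $x\mapsto x\circ g^{-1}+t$, with $g\in\GL(V)$ and $t\in\RR$. This covers linear as well as projective representations. We call such a homomorphism an \emph{action}, and we prove Theorems \ref{core} and \ref{domination} for actions. Reductivity and irreducibility refer to the linear parts $g$.

The \emph{displacement function} of $x\in\NN$ is $f_x(\ga)=\delta(x,\ga x)$. It is subadditive and vanishes at $1$. If $\ga$ acts by $(g,t)$, then $f_x(\ga)=\log\|g\|_x-t$, where $\|g\|_x$ is the operator norm. Writing $r(g)$ for the spectral radius, we get
\begin{equation}\label{gelfand}
\lambda(\ga):=\log r(g)-t=\lim_{m\to\infty}\tfrac1m f_x(\ga^m)\leq f_x(\ga).
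\end{equation}

\subsection{Order and extension of maps}
We order $\NN$ pointwise, so that $x\leq y+t$ if and only if $\delta(x,y)\leq t$. A nonempty family that is bounded above has a supremum, computed pointwise. A nonempty family that is bounded below has an infimum, the supremum of its lower bounds. Actions preserve the order and commute with adding constants.

A map $\phi$ is \emph{$c$-Lipschitz} if $\delta(\phi x,\phi y)\leq c\,\delta(x,y)$, and \emph{nonexpansive} if this holds with $c=1$. On the preimage of a subset of $X$, a map is nonexpansive if and only if it is monotone and commutes with adding constants.

\begin{lemm}\label{extension}
Let $\Ga$ act on $\NN$ and $\NN'$, and let $O\subset\NN$ be nonempty and invariant. Every equivariant $c$-Lipschitz map $\phi:O\to\NN'$ extends to an equivariant $c$-Lipschitz map on $\NN$. In particular, if $f_{x'}\leq cf_x$, there is an equivariant $c$-Lipschitz map $\NN\to\NN'$ sending $x$ to $x'$.
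\end{lemm}

\begin{proof}
Put $\hat\phi(z)=\sup_{o\in O}(\phi(o)-c\,\delta(o,z))$. For any $o_0\in O$, every term is at most $\phi(o_0)+c\,\delta(z,o_0)$. So the supremum exists, and it equals $\phi(z)$ when $z\in O$. The map $\hat\phi$ is equivariant, and it is $c$-Lipschitz by the triangle inequality. If $f_{x'}\leq cf_x$, then $\delta(\ga x',\eta x')\leq c\,\delta(\ga x,\eta x)$ for all $\ga,\eta$. Hence $\ga x\mapsto\ga x'$ is well defined and $c$-Lipschitz.
\end{proof}

\subsection{Hulls and retracts}
Let $O\subset\NN$ be nonempty and invariant under adding constants. Put
\[
x^+=\inf\{o\in O:o\geq x\},\qquad x^-=\sup\{o\in O:o\leq x\},\qquad r_O(x)=(x^+)^-,
\]
and let $\Hull(O)=r_O(\NN)$. The \emph{defect} of a pair $(y,y')$ at $z$ is
\[
e_z(y,y')=\delta(y,z)+\delta(z,y')-\delta(y,y')\geq0.
\]
It depends only on the classes of $y,y',z$ in $X$, and it is $1$-Lipschitz for $d$ in each of them. The pair is \emph{tight at $z$} if its defect is zero.

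\begin{lemm}\label{hull}
\begin{enumerate}
\item The map $r_O$ is a nonexpansive retraction onto $\Hull(O)$, which contains $O$. It is equivariant if $O$ is invariant.
\item Each $y\in\Hull(O)$ is the supremum of the elements of $O$ below it. If $o\in O$ is below every element of $O$ that is above $y$, then $o\leq y$.
\item For $y\in\Hull(O)$ and $o\in O$, we have
\[
\inf_{o'\in O}e_y(o,o')=\inf_{o'\in O}e_y(o',o)=0.
\]
\item The set $O$ is a retract if and only if $\Hull(O)=O$.
\end{enumerate}
\end{lemm}

\begin{proof}
The map $r_O$ is monotone, commutes with adding constants, and fixes $O$. Let $y=r_O(x)$. The elements of $O$ below $y$ are exactly those below $x^+$. Since $x^+$ is an infimum of elements of $O$, we have $y\leq y^+\leq x^+$. So these are also the elements of $O$ below $y^+$. This gives $r_O(y)=y$, and proves (1) and (2).

For (3), let $\varepsilon>0$ and normalize $o$ so that $\delta(o,y)=0$. Then $o+\varepsilon\not\leq y$, so by (2) there is $o'\geq y$ in $O$ with $\delta(o,o')>-\varepsilon$. Thus $e_y(o,o')<\varepsilon$. Next normalize $o$ so that $\delta(y,o)=0$. Then $y\not\leq o-\varepsilon$, so by (2) there is $o'\leq y$ in $O$ with $\delta(o',o)>-\varepsilon$. Thus $e_y(o',o)<\varepsilon$.

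For (4), let $s$ be a nonexpansive retraction onto $O$, and let $y\in\Hull(O)$. Then $s(y)\in O$ is above every element of $O$ below $y$, and below every element of $O$ above $y$. By (2), $s(y)=y$. The converse follows from (1).
\end{proof}

In particular, an invariant retract $Y$ has an equivariant retraction $r_Y$. This retraction induces a $1$-Lipschitz retraction of $(X,d)$. As $X$ is complete, contractible and geodesic, so is $Y$.

\section{The core associated with a length spectrum}\label{cores}

\subsection{Subadditive majorants}

\begin{lemm}\label{average}
Let $f:\Ga\to\RR$ be subadditive, and suppose that $f_{x_0}\leq f+D$ for some $x_0\in\NN$ and $D\in\RR$. Then
\[
x=\sup_{\ga\in\Ga}\big(\ga x_0-f(\ga^{-1})\big)
\]
exists, and satisfies $f_x\leq f$ and $x_0-f(1)\leq x\leq x_0+D$.
\end{lemm}

\begin{proof}
The bounds on $x$ follow from $\delta(\ga x_0,x_0)=f_{x_0}(\ga^{-1})$ and from the term $\ga=1$. For $\eta\in\Ga$, subadditivity gives
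\[
\eta x=\sup_\ga\big(\ga x_0-f(\ga^{-1}\eta)\big)\geq x-f(\eta).\qedhere
\]
\end{proof}

\begin{prop}\label{realize}
Consider a reductive action, and let $f\geq\lambda$ be subadditive. Then there is $x\in\NN$ with $f_x\leq f$.
\end{prop}

\begin{proof}
Over a finite extension of $\KK$, the space $V$ is a direct sum of absolutely irreducible subspaces $V_i$. By Burnside's theorem there are finitely many $\ga_j\in\Ga$, acting by $(g_j,t_j)$, such that the $g_j$ span each $\End(V_i)$. The trace form on $\End(V_i)$ is nondegenerate. Hence, for a fixed $x_0$ and any $\ga$ acting by $(g,t)$,
\[
\log\|g\|_{x_0}\leq C+\max_{i,j}\log|\mathrm{tr}(gg_j|V_i)|\leq C+\max_j\big(\lambda(\ga\ga_j)+t+t_j\big),
\]
with $C$ independent of $\ga$. Since $\lambda(\ga\ga_j)\leq f(\ga)+f(\ga_j)$, the function $f_{x_0}-f$ is bounded above. Lemma \ref{average} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{domination}]
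If $\phi$ exists, then $f_{\phi x}\leq cf_x$, so $\lambda_{\rho'}\leq c\lambda_\rho$ by \eqref{gelfand}. Conversely, suppose $\lambda_{\rho'}\leq c\lambda_\rho$ and choose $x\in\NN$. Then $cf_x$ is a subadditive majorant of $\lambda_{\rho'}$. Proposition \ref{realize} gives $x'$ with $f_{x'}\leq cf_x$, and Lemma \ref{extension} gives $\phi$. Applying the inequality to $(x,x+t)$ and to $(x+t,x)$ shows that $\phi(x+t)=\phi(x)+ct$, so $\phi$ descends to the buildings.
\end{proof}

The infimum of a chain of subadditive majorants of $\lambda$ is again one. By Zorn's lemma, each subadditive majorant lies above an element of $\MM(\lambda)$. For a reductive action, Proposition \ref{realize} and \eqref{gelfand} show that every element of $\MM(\lambda)$ is a displacement function.

\subsection{Rigid retracts}
We call an invariant retract $Y$ \emph{rigid} if it has the following property. For every action on a space of norms $\NN'$ with the same function $\lambda$, every equivariant nonexpansive map $Y\to\NN'$ preserves $\delta$. Such a map is then injective.

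\begin{prop}\label{rigid}
Suppose that $f_{x_0}\in\MM(\lambda)$, and let $O=\Ga x_0+\RR$. Then $Y=\Hull(O)$ is a rigid invariant retract.
\end{prop}

\begin{proof}
By Lemma \ref{hull}, $Y$ is an invariant retract. Let $\phi:Y\to\NN'$ be as in the definition. The function $f_{\phi x_0}$ is a subadditive majorant of $\lambda$ below $f_{x_0}$, so it equals $f_{x_0}$. Therefore $\phi$ preserves $\delta$ on $O$.

Let $y,y'\in Y$ satisfy $\phi y\leq\phi y'$. If $o,o'\in O$ satisfy $o\leq y$ and $y'\leq o'$, then $\phi o\leq\phi o'$, hence $o\leq o'$. By Lemma \ref{hull}(2), we get first $o\leq y'$ and then $y\leq y'$. So $\phi$ reflects the order. As it commutes with adding constants, it preserves $\delta$.
\end{proof}

\begin{lemm}\label{image}
Let $Y$ be a rigid invariant retract. Then $Y$ is a core. If $\phi:Y\to\NN'$ is as in the definition of rigidity, then $\phi(Y)$ is a rigid invariant retract.
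\end{lemm}

\begin{proof}
Let $Z\subset Y$ be an invariant retract. Then $r_Z$ is injective on $Y$, and $r_Z(r_Zy)=r_Zy$. So $y=r_Zy$ for all $y\in Y$, and $Z=Y$.

The map $\phi$ preserves $\delta$, so Lemma \ref{extension} extends $\phi^{-1}$ to a nonexpansive map $\chi:\NN'\to\NN$. Then $\phi\circ r_Y\circ\chi$ is a nonexpansive retraction onto $\phi(Y)$. R igidity passes from $Y$ to $\phi(Y)$ by composing with $\phi$.
\end{proof}

\subsection{Proof of Theorem \ref{core}}
Since the action is reductive, Proposition \ref{rigid} provides a rigid invariant retract $Y_0$. If $Z$ is any invariant retract, then $r_Z(Y_0)\subset Z$ is a rigid core by Lemma \ref{image}. This proves (1), and shows that \emph{every core is rigid}.

Suppose that $\lambda_\rho=\lambda_{\rho'}$. Theorem \ref{domination} gives an equivariant nonexpansive map $\phi:\NN\to\NN'$. Then $r_{Y'}\circ\phi$ preserves $\delta$ on $Y$. Its image is an invariant retract contained in $Y'$, hence equals $Y'$. The converse follows from \eqref{gelfand}, and (2) is proved.

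We prove (3) in three steps. Let $Y$ be a core.

\smallskip
\emph{The image of $Y$ is $\MM(\lambda)$.} Let $y\in Y$, and choose $x$ with $f_x\in\MM(\lambda)$ and $f_x\leq f_y$. Lemma \ref{extension} gives an equivariant nonexpansive map sending $y$ to $x$. By rigidity $f_y=f_x$. Conversely, if $f_x\in\MM(\lambda)$, then $f_{r_Yx}\leq f_x$, so $f_{r_Yx}=f_x$.

\smallskip
\emph{If $y,y'\in Y$ and $f_y=f_{y'}$, then $y'\in y+\RR$.} We first note that $\{x:f_x\leq f_y\}$ is bounded in $X$. Indeed, finitely many linear parts span $\End(V)$, so the elementary matrices of a fixed basis $(e_i)$ have uniformly bounded operator norms for these $x$. It follows that $x(\sum c_ie_i)$ is within a fixed constant of $x(e_1)+\max\log|c_i|$.

By Lemma \ref{extension}, composed with $r_Y$, there is an equivariant nonexpansive map $\theta:Y\to Y$ with $\theta y=y'$. The points $\theta^my$ belong to the bounded set above. So the subadditive sequences $a_m=\delta(\theta^my,y)$ and $b_m=\delta(y,\theta^my)$ satisfy $0\leq a_m+b_m\leq C$. Let $\tau=\lim a_m/m$. By Fekete's lemma $a_m\geq m\tau$ and $b_m\geq-m\tau$. Hence $\theta^my-m\tau$ stays between $y-C$ and $y+C$. We may therefore define on $Y$ the equivariant nonexpansive map
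\[
\Theta(z)=\inf_{l}\sup_{m\geq l}\,(\theta^mz-m\tau).
\]
It satisfies $\Theta(\theta y-\tau)=\Theta(y)$, and it is injective by rigidity. So $y'=y+\tau$.

\smallskip
\emph{The map is isometric.} The triangle inequality gives $|f_y-f_{y'}|\leq d(y,y')$. Conversely let $D=\sup(f_{y'}-f_y)$. Lemma \ref{average}, with $x_0=y'$ and $f=f_y$, gives $x$ such that $f_x\leq f_y$ and $y'\leq x\leq y'+D$. The point $r_Yx$ satisfies the same inequalities. As $f_y$ is minimal, the previous step gives $r_Yx\in y+\RR$. Thus $d(y,y')\leq D$.

Equivariance is the identity $f_{\eta y}(\ga)=f_y(\eta^{-1}\ga\eta)$. \qed

\section{Weakly convex subspaces in $A_2$-buildings}\label{weak}

In this section $n=3$. Suppose that $d(x,y)=d(x,z)+d(z,y)$. Then both $\delta(x,y)$ and $\delta(y,x)$ are additive through $z$. So $t_1$, $t_3$ and $t_1+t_2+t_3$ are additive, and hence so is $d^\Cc$. The converse is clear. Thus \emph{a subset is weakly convex if and only if any two of its points are joined within it by a $d$-geodesic}. In particular retracts are weakly convex, and it remains to prove the other implication.

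\subsection{A local criterion}

\begin{prop}\label{local}
Let $Y\subset X$ be weakly convex, let $Y_0\subset Y$ be connected, and let $z\in X$. Suppose that:
\begin{enumerate}
\item some pair of points of $Y_0$ is tight at $z$;
\item for each $y\in Y_0$ there are $y',y''\in Y$ such that $(y,y')$ and $(y'',y)$ are tight at $z$.
\end{enumerate}
Then $z\in Y$.
\end{prop}

\begin{proof}
Extending scalars preserves splitting bases, hence $\delta$ and $d^\Cc$. So we may assume that $\KK$ has value group $\RR_{>0}$. Suppose that $z\notin Y$.

Lift $z$ to a norm. The quotient $\bar V=\{z\leq0\}/\{z<0\}$ has dimension $3$ over the residue field. The space of directions at $z$ is the incidence graph of the projective plane $\mathbb P(\bar V)$, and the map $\sigma$ sending $y\in Y$ to its direction at $z$ is continuous.

The images of the sets $\{z\leq0,\ y\leq s\}$, for $s\in\RR$, form a filtration of $\bar V$. Let $P(y)$ be its smallest nonzero term and $Q(y)$ its largest proper term, so that $P(y)\subset Q(y)$. Either these are a point and a line, and $\sigma(y)$ is interior to the edge joining them, or they coincide, and $\sigma(y)$ is that vertex.

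Consider vectors $v$ with $z(v)=0$, and use bases splitting $z$ and $y$, or $z$ and $y'$. The function $y-z$ is maximal at $v$ exactly when $\bar v\notin Q(y)$. The reductions of the vectors $v$ at which $z-y'$ is maximal are the nonzero elements of $P(y')$. Since the supremum defining $\delta(y,y')$ is attained, we obtain
\begin{equation}\label{tight}
(y,y')\text{ is tight at }z\iff P(y')\not\subset Q(y).
\end{equation}

Let $\Sigma$ be the set of vertices that belong to $\sigma(Y)$. We claim that \emph{every point in $\Sigma$ lies on every line in $\Sigma$}. Otherwise there are $y,y'\in Y$ such that $\sigma(y)$ is a line and $\sigma(y')$ is a point not on it. By \eqref{tight}, both $(y,y')$ and $(y',y)$ are tight. So $d^\Cc(y,y')$ is the sum of $d^\Cc(y,z)$ and $d^\Cc(z,y')$, and these two vectors lie on the same singular ray. That ray is extremal in the Weyl chamber. Hence the $\mathrm{CAT}(0)$ distance is additive through every point through which $d^\Cc(y,y')$ is additive. So the $\mathrm{CAT}(0)$ segment is the only $d$-geodesic from $y$ to $y'$, and it contains $z$. This contradicts $z\notin Y$.

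The set $\sigma(Y)$ is connected. By (1) and \eqref{tight}, it is not contained in one open edge. So it is covered by the open stars of the vertices in $\Sigma$. Distinct vertices of the same type have disjoint open stars. Hence, if all the vertices in $\Sigma$ have the same type, there is only one. Also $\Sigma$ cannot contain two points and two lines, by the claim. In all cases, $\Sigma$ contains exactly one point or exactly one line.

Suppose that $\Sigma$ contains exactly one point $p$. Then $p\subset Q(y)$ for every $y\in Y$. For $y\in Y_0$, the existence of $y''$ and \eqref{tight} give $P(y)\neq p$. So $\sigma(Y_0)$ avoids the open star of $p$, and is covered by the open stars of lines. Being connected, it lies in the open star of a single line $q$. Then $P(y')\subset q=Q(y)$ for all $y,y'\in Y_0$, which contradicts (1).

Suppose that $\Sigma$ contains exactly one line $q$. Then $P(y)\subset q$ for every $y\in Y$. For $y\in Y_0$, the existence of $y'$ gives $Q(y)\neq q$. So $\sigma(Y_0)$ lies in the open star of a single point, which again contradicts (1).
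\end{proof}

\subsection{Proof of Theorem \ref{ranktwo}}
At a point of the hull, Lemma \ref{hull}(3) only provides pairs of small defect. The next lemma makes them tight.

\begin{lemm}\label{tighten}
Let $A,B\subset X$ be compact and nonempty, and let $z\in X$. Suppose that for each $y\in A$ there is $y'\in B$ with $e_z(y,y')\leq\varepsilon$. Then there is $z'$ with $d(z,z')\leq\varepsilon$ such that:
\begin{enumerate}
\item for each $y\in A$, some pair $(y,y')$ with $y'\in B$ is tight at $z'$;
\item every pair $(y,y')$ with $y'\in B$ that is tight at $z$ is tight at $z'$.
\end{enumerate}
The same holds with all pairs reversed.
\end{lemm}

\begin{proof}
Lift $z$ to a norm, and let $w=\inf_{y'\in B}(y'+\delta(z,y'))$, so that $w\geq z$. For $y\in A$,
\[
\delta(y,w)=\max_{y'\in B}\big(\delta(y,y')-\delta(z,y')\big)\geq\delta(y,z)-\varepsilon.
\]
Let $z'$ be the supremum of $z$ and of the norms $y-\delta(y,w)$, for $y\in A$. Then $z\leq z'\leq z+\varepsilon$ and $z'\leq w$. So $\delta(\cdot,z')\leq\delta(\cdot,z)$, and $\delta(z',y')\leq\delta(z,y')$ for $y'\in B$. This proves (2). If $y\in A$ and $y'$ attains the maximum above, then
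\[
\delta(y,z')+\delta(z',y')\leq\delta(y,w)+\delta(z,y')=\delta(y,y'),
\]
which proves (1). For the reversed statement, reverse the order on $\NN$.
\end{proof}

Let $Y$ be nonempty, closed and weakly convex. Let $x\in\Hull(Y)$ and $\varepsilon>0$. By Lemma \ref{hull}(3) there are $a,b\in Y$ with $e_x(a,b)\leq\varepsilon$. Let $Y_0\subset Y$ be a geodesic from $a$ to $b$. By Lemma \ref{hull}(3) and compactness, we can add finitely many points of $Y$ to $Y_0$ and obtain a set $Y_1$ with the following property: for each $y\in Y_0$ there are $y',y''\in Y_1$ with $e_x(y,y')\leq\varepsilon$ and $e_x(y'',y)\leq\varepsilon$.

Starting from $x$, we apply Lemma \ref{tighten} three times:
\begin{itemize}
\item with $A=\{a\}$ and $B=\{b\}$, which moves the point by at most $\varepsilon$;
\item with $A=Y_0$ and $B=Y_1$, which moves it by at most $2\varepsilon$;
\item in the reversed form, with $A=Y_0$ and $B=Y_1$, which moves it by at most $4\varepsilon$.
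\end{itemize}
In the last two steps, tight pairs of points of $Y_1$ remain tight. So the resulting point $z$ satisfies the hypotheses of Proposition \ref{local}. Hence $z\in Y$, and $d(x,z)\leq7\varepsilon$. As $Y$ is closed, $x\in Y$. Thus $\Hull(Y)=Y$, and $Y$ is a retract. \qed

\medskip
Corollary \ref{coro} follows from Theorems \ref{core} and \ref{ranktwo}. For its last assertion, note that a closed invariant subset of a cocompact set is cocompact. So a subspace as in that assertion exists if and only if the core is cocompact.

\section{Degenerations of Hitchin representations}\label{deg}

In this section we fix $x_1\in\NN$ and write $x_\ga=\ga x_1$. The letter $C$ denotes constants that may change from line to line.

\subsection{Cobounded cores}
Let $\Ga$ be a hyperbolic group with a word metric. An action is \emph{coarsely additive} if for each $R$ there is $C$ such that
\[
\delta(x_\zeta,x_\ga)+\delta(x_\ga,x_\eta)\leq\delta(x_\zeta,x_\eta)+C
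\]
whenever $\ga$ is within $R$ of a geodesic $[\zeta,\eta]$. This does not depend on $x_1$.

\begin{prop}\label{cobounded}
A coarsely additive reductive action of a hyperbolic group is cobounded on its core. The converse holds for undistorted actions.
\end{prop}

\begin{proof}
Choose $x_1$ with $f_{x_1}\in\MM(\lambda)$, so that $Y=\Hull(\Ga x_1+\RR)$ is a core. Let $y\in Y$ and $D=d(x_1,y)$. By Lemma \ref{hull}(3) there are $\eta,\zeta$ with $e_y(x_1,x_\eta)\leq1$ and $e_y(x_\zeta,x_1)\leq1$. Let $\mu$ be uniformly close to the three sides of a triangle with vertices $1,\eta,\zeta$. Then
\[
D\leq\delta(x_1,x_\eta)+\delta(x_\zeta,x_1)-\delta(x_\zeta,x_\eta)+2\leq d(x_1,x_\mu)+C.
\]
Along $[1,\mu]$, the function $d(x_1,x_\ga)$ changes by bounded steps. So there is $\ga\in[1,\mu]$ with $|d(x_1,x_\ga)-D|\leq C$. This element is uniformly close to $[1,\eta]$ and to $[1,\zeta]$. Put
\[
\alpha=\delta(x_1,y)-\delta(x_1,x_\ga),\qquad\beta=\delta(y,x_1)-\delta(x_\ga,x_1),
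\]
so that $|\alpha+\beta|\leq C$.

By Lemma \ref{hull}(3), $\delta(x_\ga,y)$ is the supremum over $\theta\in\Ga$ of
\[
s_\theta=\delta(x_\ga,x_\theta)-\delta(y,x_\theta).
\]
Since triangles are thin, $\ga$ is uniformly close to $[1,\theta]$ or to $[\zeta,\theta]$. In the first case,
\[
s_\theta\leq\delta(x_1,x_\theta)-\delta(x_1,x_\ga)-\delta(y,x_\theta)+C\leq\alpha+C.
\]
In the second case, by the choice of $\zeta$,
\[
s_\theta\leq\delta(x_\zeta,y)-\delta(x_\zeta,x_\ga)+C\leq\delta(x_\zeta,x_1)-\delta(y,x_1)-\delta(x_\zeta,x_\ga)+C\leq-\beta+C.
\]
Hence $\delta(x_\ga,y)\leq\alpha+C$. Exchanging the arguments of $\delta$, and the roles of $\eta$ and $\zeta$, gives $\delta(y,x_\ga)\leq\beta+C$. So $d(y,x_\ga)\leq C$, with $C$ independent of $y$.

Conversely, suppose that the action is undistorted and cobounded on $Y$. Then the geodesic space $Y$ is quasi-isometric to $\Ga$, hence hyperbolic. By the Morse lemma, the image of $[\zeta,\eta]$ is uniformly close to a $d$-geodesic, and $\delta$ is additive along $d$-geodesics.
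\end{proof}

\begin{rema}
If $\KK$ is a local field, then $X$ is proper. So an undistorted reductive hyperbolic subgroup of $\PGL_3(\KK)$ preserves a nonempty closed cocompact weakly convex subspace if and only if it is coarsely additive.
\end{rema}

\subsection{Actions with a positive cross ratio}\label{positive}
From now on $\Ga=\pi_1(S)$ acts cocompactly on the hyperbolic plane, with base point $o$. Let $\Lambda$ be the set of fixed points of nontrivial elements on the circle at infinity. By an \emph{arc} we mean a nondegenerate closed arc with endpoints in $\Lambda$, intersected with $\Lambda$.

Let $\rho:\Ga\to\GL(V)$ be absolutely irreducible. Suppose given equivariant maps $a\mapsto[v_a]$ and $b\mapsto[\varphi_b]$ from $\Lambda$ to $\mathbb P(V)$ and $\mathbb P(V^*)$. Put $M(a,b)=\log|\varphi_b(v_a)|$. We assume that $M(a,b)=-\infty$ exactly when $a=b$, and that
\begin{equation}\label{monge}
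M(a,b)+M(a',b')\geq M(a,b')+M(a',b)
\end{equation}
whenever $a,a',b,b'$ are in cyclic order.

\begin{prop}\label{proper}
Such an action is coarsely additive. If it is undistorted, its core is a proper metric space.
\end{prop}

Let $x^*$ denote the norm dual to $x$, so that $\delta(x^*,y^*)=\delta(y,x)$. Put
\[
E_x(a,b)=x(v_a)+x^*(\varphi_b)-M(a,b)\geq0.
\]
We have $E_{\ga x}(\ga a,\ga b)=E_x(a,b)$, and $E_y\leq E_x+d(x,y)$. By irreducibility, the $v_a$ span $V$. A finite subset of $\Lambda$ can be moved into any given arc by an element of $\Ga$, so the $v_a$ with $a$ in an arc already span $V$. The same holds for the $\varphi_b$.

\begin{lemm}\label{bounded}
For each $R$, the function $E_{x_1}$ is bounded on the pairs $(a,b)$ whose geodesic passes within $R$ of $o$.
\end{lemm}

\begin{proof}
By compactness it suffices to treat $I\times J$, for disjoint arcs $I$ and $J$. By \eqref{monge}, the difference between the two sides of \eqref{monge} is bounded on $I^2\times J^2$ by its value at the endpoints. Choose bases $(v_{a_i})$ and $(\varphi_{b_i})$ with $a_i\in I$ and $b_i\in J$. Up to bounded errors on $I\times J$, we then have
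\begin{gather*}
M(a,b)=M(a,b_1)+M(a_1,b),\\
x_1(v_a)=\max_iM(a,b_i)=M(a,b_1),\qquad x_1^*(\varphi_b)=\max_iM(a_i,b)=M(a_1,b).
\end{gather*}
So $E_{x_1}$ is bounded there.
\end{proof}

\begin{lemm}\label{busemann}
For each $R$ there is $C$ with the following property. If the ray from $\ga o$ to $a\in\Lambda$ passes within $R$ of $\eta o$, then
\[
\delta(x_\ga,x_\eta)\leq x_\ga(v_a)-x_\eta(v_a)+C,\qquad
\delta(x_\eta,x_\ga)\leq x_\ga^*(\varphi_a)-x_\eta^*(\varphi_a)+C.
\]
\end{lemm}

\begin{proof}
We may assume $\eta=1$. Choose $b\in\Lambda$ such that the geodesic $(b,a)$ passes within $1$ of $\ga o$. It then passes within $R+1$ of $o$, so the angle at $o$ between $a$ and $b$ is at least some $\theta(R)>0$. Fix a finite cover of $\Lambda$ by arcs of angle less than $\theta(R)/2$, and let $I$ be one of them containing $a$.

For $a'\in I$, the geodesic $(b,a')$ passes uniformly close to $o$. It also passes uniformly close to $\ga o$, since $\ga o$ is uniformly close to the ray from $o$ to $b$. By Lemma \ref{bounded}, $E_{x_\ga}(a',b)$ and $E_{x_1}(a',b)$ are bounded. So $x_\ga(v_{a'})-x_1(v_{a'})$ is within $C$ of $x_1^*(\varphi_b)-x_\ga^*(\varphi_b)$, which does not depend on $a'$.

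Fix once and for all a basis $(v_{a_i})$ with $a_i\in I$. The norm $x_1$ is within $C$ of a norm split by this basis. Hence
\[
\delta(x_\ga,x_1)\leq\max_i\big(x_\ga(v_{a_i})-x_1(v_{a_i})\big)+C.
\]
This proves the first inequality. The second is the first for the dual representation.
\end{proof}

\begin{proof}[Proof of Proposition \ref{proper}]
Suppose that $\ga o$ is within $R$ of the segment $[\zeta o,\eta o]$. Choose $a\in\Lambda$ such that the ray from $\zeta o$ to $a$ passes within $1$ of $\eta o$. Lemma \ref{busemann}, applied twice, gives
\[
\delta(x_\zeta,x_\ga)+\delta(x_\ga,x_\eta)\leq x_\zeta(v_a)-x_\eta(v_a)+C\leq\delta(x_\zeta,x_\eta)+C.
\]
Since the orbit map to the hyperbolic plane is a quasi-isometry, the action is coarsely additive.

Suppose now that the action is undistorted. Given $a\neq b$, let $\ga o$ be an orbit point nearest to the projection of $o$ on the geodesic $(a,b)$. The rays from $o$ to $a$ and to $b$ pass uniformly close to $\ga o$. Adding the two inequalities of Lemma \ref{busemann} gives $E_{x_1}(a,b)\geq d(x_1,x_\ga)-C$. Therefore
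\begin{equation}\label{coercive}
\text{a bound on $E_{x_1}(a,b)$ gives a bound on the distance from $o$ to $(a,b)$.}
\end{equation}

We next choose a convenient core. For $x\in\NN$, put
\[
c_b(x)=\sup_a\big(M(a,b)-x(v_a)\big),\qquad\psi(x)=\sup_b\big(\log|\varphi_b|-c_b(x)\big).
\]
The numbers $c_b(x)$ are finite. The function $y=\psi(x)$ satisfies $y(v_a)\leq x(v_a)$. It is a norm, because the $v_a$ and the $\varphi_b$ span. The map $\psi$ is equivariant and nonexpansive. So it sends any core to a core $Y$, by Lemma \ref{image}. Moreover
\[
c_b(x)\leq c_b(y)\leq y^*(\varphi_b)\leq c_b(x).
\]
Thus $\psi(y)=y$, and for $y,y'\in Y$ we have
\begin{equation}\label{conjugate}
y(v_a)=\sup_b\big(M(a,b)-y^*(\varphi_b)\big),\qquad\delta(y,y')=\sup_a\big(y(v_a)-y'(v_a)\big).
\end{equation}

Consider the set $B$ of $y\in Y$ with $x_1-D\leq y\leq x_1+D$. In the first formula of \eqref{conjugate}, only the $b$ with $E_y(a,b)\leq1$ matter. For $y\in B$, these make an angle with $a$ at $o$ that is bounded below, by \eqref{coercive}. So $\Lambda$ is covered by finitely many arcs $I$, each with a disjoint arc $J$, such that for $a\in I$ and $y\in B$ the supremum may be taken over $b\in J$.

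Let $b_-,b_+$ be the endpoints of $J$, and let $g(a)=M(a,b_+)-M(a,b_-)$. By \eqref{monge}, $g$ is monotone on $I$, hence bounded. For $b\in J$, the functions $M(\cdot,b)-M(\cdot,b_-)$ and $M(\cdot,b_+)-M(\cdot,b)$ are monotone on $I$ in the same direction, and their sum is $g$. Therefore $h_y(a)=y(v_a)-M(a,b_-)$ satisfies
\[
|h_y(a)-h_y(a')|\leq|g(a)-g(a')|\qquad(a,a'\in I).
\]
So the $h_y$, for $y\in B$, are $1$-Lipschitz functions on the bounded set $g(I)\subset\RR$, and they are uniformly bounded at one point. By the Arzel\`a--Ascoli theorem they form a totally bounded family for the supremum norm. By the second formula of \eqref{conjugate}, $B$ is totally bounded. Since $Y$ is complete, it is proper.
\end{proof}

\subsection{Proof of Theorem \ref{hitchin}}
We use the following known results.
\begin{itemize}
\item[(a)] After scaling, $L$ is the $\Cc$-length spectrum of a representation $\rho:\Ga\to\SL_n(\FF)$. Here $\FF$ is real closed, with an ultrametric absolute value compatible with its order, and $\rho$ lies in the extension to $\FF$ of the semialgebraic set of lifts of Hitchin representations \cite{BIPPc}.
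\item[(b)] For a real Hitchin representation, each nontrivial element has real eigenvalues with distinct moduli. The attracting flags define an equivariant positive map $\xi$ on $\Lambda$ \cite{Lab,FG}.
\item[(c)] If $L$ has positive systole, then $\|L(\ga)\|$ is at least a positive constant times the hyperbolic length of $\ga$ \cite{BIPPa}.
\item[(d)] If the translation lengths of an isometric action of $\Ga$ are at least a positive constant times the hyperbolic lengths, the action is undistorted \cite{DGLM}.
\end{itemize}

For finitely many given elements of $\Ga$, (b) is a first order statement. By the Tarski--Seidenberg principle it holds for $\rho$, with moduli taken in the ordered field $\FF$.

Let $v_a\in\bigwedge^k\FF^n$ represent the $k$-dimensional subspace of $\xi(a)$. Let $\varphi_b$ be the linear form on $\bigwedge^k\FF^n$ given by exterior product with the $(n-k)$-dimensional subspace of $\xi(b)$. Distinct flags $\xi(a),\xi(b)$ are transverse, so $\varphi_b(v_a)=0$ exactly when $a=b$.

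We check \eqref{monge} (compare \cite{MZ}). Let $a,a',b,b'$ be in cyclic order. By positivity there is a basis in which $\xi(b')$ is the standard flag $F$, $\xi(b)$ is the opposite flag, $\xi(a)=uF$ and $\xi(a')=uu'F$. Here $u,u'$ are lower unitriangular with nonnegative minors. Let $\Delta$ denote the lower left $k\times k$ minor. The inequality \eqref{monge} reads $|\Delta(uu')|\geq|\Delta(u)|$. It holds because $\Delta(uu')\geq\Delta(u)>0$, by the Cauchy--Binet formula.

Let $W$ be the span of the $v_a$, modulo the common kernel of the $\varphi_b$. For $k=1$, positivity gives $W=\FF^n$. For $\ga\neq1$, the eigenvalue of largest modulus of $\bigwedge^k\rho(\ga)$ is simple. Its eigenprojection is a polynomial in $\bigwedge^k\rho(\ga)$, and is a multiple of $v_{\ga^+}\otimes\varphi_{\ga^-}$. Products of these projections give nonzero multiples of all the operators $v_a\otimes\varphi_b$, which span $\End(W)$. So $W$ is absolutely irreducible. It contains the top eigenline of each element, so the function $\lambda$ of the linear action on $W$ is $\lambda_k$.

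Extend scalars to a spherically complete field. The action on $W$ satisfies the hypotheses of \S\ref{positive}, and its core is $\MM(\lambda_k)$ by Theorem \ref{core}(3). Propositions \ref{proper} and \ref{cobounded} now give (1).

On the closed Weyl chamber, the sum of the first $k$ coordinates is at least a positive constant times the norm. Also $d(x,\ga x)\geq\lambda_k(\ga)+\lambda_k(\ga^{-1})$ for all $x$. So if the systole is positive, the action is undistorted by (c) and (d). By Proposition \ref{proper} the core is a proper metric space. The action on it is proper and cobounded, hence cocompact. It is free because $\Ga$ is torsion free. This proves (2). Finally, (3) is Theorem \ref{core}(2). \qed

\end{document}
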